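\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Defn}[Theorem]{Definition}
\newtheorem{rem}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\cE}{\mathcal E}
\newcommand{\U}{\mathrm U}

\begin{document}
\title{Spectral gaps of permutation invariant Hamiltonians and random circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\sloppy

\begin{abstract}
We study random circuits on $n$ sites whose gates are drawn from a fixed, but otherwise arbitrary, probability measure $\mu$ on $\U(d^k)$ and are applied to uniformly chosen sites. For every fixed $t$, we prove that polynomially many gates give an approximate $t$-design, with relative error, for the group generated by the gates (or for a coset in this group, if the circuit is periodic). No universality or other condition is imposed on $\mu$. When the identity is a gate and the gates generate the swap, the same holds for every connected layout. These results follow from an inverse polynomial lower bound for the spectral gap of every permutation invariant frustration-free Hamiltonian with a fixed local interaction. Examples show that the exponent can be exponential in $d$, and that some condition on the layout is necessary.
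\end{abstract}
\maketitle

\section{Introduction}

Unitary $t$-designs go back to \cite{DCEL,GAE}, where they replace the Haar measure in problems involving only moments of low order. The simplest candidates for such designs are random circuits, that is, products of independent gates each of which acts on a bounded number of the $n$ sites. For universal gates, Harrow and Low \cite{HL} proved that polynomially many gates suffice when $t=2$, and Brand\~ao, Harrow and Horodecki \cite{BHH} did so for all $t$. See also \cite{OSH} for general universal gate sets, \cite{CHH,BH} for much sharper estimates, and \cite{Go} for the earlier analogue concerning classical reversible circuits.

Gates which are not universal generate a smaller closed group $\Gamma_n$. The problem is then to decide whether polynomially many random gates still imitate the Haar measure of $\Gamma_n$. So far, it has been attacked one family of groups at a time. Orthogonal and Clifford groups are treated in \cite{OSP,BH}, and lower bounds on the depth for several families are given in \cite{GHH,WGD}. For gates with a continuous symmetry, it is explained in \cite{LZLJL} why the usual methods for bounding spectral gaps break down. The case $t=2$ was later settled for $\U(1)$ and $\mathrm{SU}(d)$ symmetry in \cite{LZL}, and $\U(1)$ symmetry is studied further in \cite{Ya}. These works depend on a description of $\Gamma_n$ or of its invariants. For a general gate set no such description is available, and we know of no earlier polynomial bound, even for $t=1$.

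In this paper we solve the problem for all gate sets and every fixed $t$. Let $\mu$ be any probability measure on the unitary group of $k$ sites, and apply $L$ independent gates with law $\mu$ to uniformly chosen sites. The product lies in a coset of a closed normal subgroup of $\Gamma_n$, and this coset is $\Gamma_n$ itself if the identity belongs to the support of $\mu$. We prove that the product is an $\varepsilon$-approximate $t$-design for the coset as soon as $L\geq Cn^\alpha\log(2/\varepsilon)$, where $C$ and $\alpha$ depend only on $\mu$ and $t$ (see Theorem~\ref{main}). The gates need not be universal, closed under inverses, or algebraic. If the identity is a gate and the gates generate the permutations of their $k$ sites, then the uniform choice of sites can be replaced by any connected layout (see Theorem~\ref{layoutdesign}). In particular, any set of classical reversible gates, over any finite alphabet, reproduces the $t$-wise statistics of its group or coset in polynomial size (see Corollary~\ref{rev}).

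Behind these statements is a theorem on Hamiltonians. Let $h$ be a positive semidefinite operator on $k$ sites and let $H_n(h)$ be the sum of its copies over all $k$-tuples of distinct sites. We show that the least nonzero eigenvalue of $H_n(h)$ is at least $cn^{-\alpha}$ (see Theorem~\ref{gapthm}). Thus a permutation invariant frustration-free Hamiltonian with a fixed interaction never has a superpolynomially small gap. Brown and Viola \cite{BV} had already written permutation invariant moment operators in terms of bosons, and they analyzed the universal case by a mean-field expansion. Rigorous expansions of this kind, near nondegenerate classical minima, can be found in \cite{MW}. In our setting the classical minima form an arbitrary projective variety, possibly singular, and we use no expansion. Instead, we assemble the centralizer algebras of all symmetric groups into one graded polynomial ring. The operators $H_n(h)$ for all $n$ then come from a single homogeneous ideal, and their gaps measure the cost of division by the generators of this ideal. That cost is controlled by a theorem of Siu \cite{Siu} on holomorphic functions of polynomial growth.

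There is no exponent which works for all gate sets. Indeed, $\alpha$ can be exponential in the dimension of a site, already for $k=2$ and $t=1$. Moreover, on a line without swaps a fixed gate set may need exponentially many gates (see Proposition~\ref{lower}). Our proof gives neither a value of $\alpha$ nor its dependence on $t$. So it does not improve the estimates for the particular groups mentioned above.

We arrange the paper as follows. Section~2 contains the division estimate for homogeneous ideals. In section~3, we turn it into a lower bound for spectral gaps. This bound is applied to random circuits in section~4. Finally, the two examples are given in section~5.

\section{Symmetric tensors and division in homogeneous ideals}

Throughout, Hilbert spaces are complex and finite dimensional, and inner products are linear in the first variable. In this section we prove that division by the generators of a homogeneous ideal costs at most a power of the degree.

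Let $E=\mathbb C^m$. The symmetric group $\mathfrak S_n$ acts on $E^{\otimes n}$ by permuting the factors. Let $R_n$ be the subspace of invariants, with the norm $\|\cdot\|$ inherited from $E^{\otimes n}$, and let $\Pi_n$ be the orthogonal projection onto $R_n$. Then $R=\bigoplus_{n\geq0}R_n$ is a graded algebra with product
\begin{equation}\label{prod}
fg=\Pi_{n+l}(f\otimes g),\qquad f\in R_n,\ g\in R_l.
\end{equation}
For $f\in R_n$ and $z\in\mathbb C^m$, put $f(z)=\langle f,\bar z^{\otimes n}\rangle$. This identifies $R$ with $\mathbb C[z_1,\ldots,z_m]$ as a graded algebra. We write $|f|_\infty=\max_{|z|=1}|f(z)|$.

\begin{Lemma}\label{norms}
For any $f\in R_n$, we have $|f|_\infty\leq\|f\|\leq(n+1)^{m/2}|f|_\infty$.
\end{Lemma}
\begin{proof}
The first inequality is the Cauchy--Schwarz inequality. For the second one, average the orthogonal projection onto $\mathbb C\bar z^{\otimes n}$ over the unit sphere. The result is an operator on $R_n$ of trace $1$ which commutes with $\U(m)$. Since $R_n$ is an irreducible $\U(m)$-module, this operator is the scalar $1/\dim R_n$. So the mean of $|f(z)|^2$ over the sphere is $\|f\|^2/\dim R_n$. It remains to note that $\dim R_n\leq(n+1)^m$.
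\end{proof}

Let $\mathbb B$ be the open unit ball in $\mathbb C^m$ and let $\mathcal O(\mathbb B)$ be the ring of holomorphic functions on it. A function $F\in\mathcal O(\mathbb B)$ has \emph{polynomial growth} if there are $c,\beta>0$ such that $|F(z)|\leq c(1-|z|)^{-\beta}$ for all $z\in\mathbb B$. We need the following two classical results. The first one is due to H.~Cartan; it combines the closure of modules theorem with Theorem~B (see \cite[Chapters~VI--VII]{Ho}). The second one is \cite[Theorem~2]{Siu}, where $\mathbb B$ may be any bounded Stein open set.

\begin{Theorem}\label{siu}
Let $f_1,\ldots,f_r$ be polynomials and let $J$ be the ideal which they generate in $\mathcal O(\mathbb B)$.
\begin{enumerate}
\item[(1)] $J$ is closed under locally uniform convergence.
\item[(2)] If $F\in J$ has polynomial growth, then $F=\sum_{j=1}^rf_jG_j$ for some $G_1,\ldots,G_r\in\mathcal O(\mathbb B)$ of polynomial growth.
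\end{enumerate}
\end{Theorem}

Now fix $k\geq1$ and $f_1,\ldots,f_r\in R_k$. For $n\geq k$, define
\begin{equation}\label{Tn}
T_n:R_{n-k}^{\oplus r}\rightarrow R_n,\qquad(g_1,\ldots,g_r)\mapsto\sum_{j=1}^rf_jg_j,
\end{equation}
where the direct sum is orthogonal. The image of $T_n$ is the part of degree $n$ of the ideal $(f_1,\ldots,f_r)$ of $R$.

\begin{Prop}\label{division}
There are $C,\alpha>0$ with the following property. For any $n\geq k$ and any $f$ in the image of $T_n$, there is a $g\in R_{n-k}^{\oplus r}$ such that $T_ng=f$ and $\|g\|\leq Cn^\alpha\|f\|$.
\end{Prop}
\begin{proof}
In each single degree such an estimate holds with some finite constant. So, if the result were false, we could find integers $k<n_1<n_2<\cdots$ and unit vectors $u_s$ in the image of $T_{n_s}$ such that
\begin{equation}\label{bad}
\|g\|>n_s^{\,s}\quad\text{whenever }T_{n_s}g=u_s.
\end{equation}
By Lemma~\ref{norms}, $|u_s(z)|\leq|z|^{n_s}$. Hence $F=\sum_{s\geq1}u_s$ converges locally uniformly on $\mathbb B$, and $|F(z)|\leq(1-|z|)^{-1}$. Its partial sums lie in $J$. Thanks to Theorem~\ref{siu}(1)--(2), we can write $F=\sum_jf_jG_j$, where $|G_j(z)|\leq c(1-|z|)^{-\beta}$ for some $c,\beta>0$ and all $j$.

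Let $g_{j,l}\in R_l$ be the term of degree $l$ in the Taylor series of $G_j$ at $0$. For $|z|=1$ and $0<\lambda<1$,
$$\lambda^lg_{j,l}(z)=\frac1{2\pi}\int_0^{2\pi}G_j(\lambda e^{i\theta}z)e^{-il\theta}\,d\theta.$$
Suppose $l\geq1$ and take $\lambda=l/(l+1)$. Since $\lambda^{-l}\leq3$, we get $|g_{j,l}|_\infty\leq3c(l+1)^\beta$. By Lemma~\ref{norms} again,
\begin{equation}\label{cauchy}
\|g_{j,l}\|\leq3c(l+1)^{\beta+m/2}.
\end{equation}
Comparing the terms of degree $n_s$ in $F=\sum_jf_jG_j$ yields $u_s=\sum_jf_jg_{j,n_s-k}$. Now \eqref{bad} and \eqref{cauchy} give $n_s^{\,s}<3c\sqrt r\,n_s^{\beta+m/2}$ for all $s$, a contradiction.
\end{proof}

\begin{rem}
Proposition~\ref{division} is a weak form of the stable division property studied by Shalit \cite{Sh}, in which no loss in the degree is allowed. It belongs to the circle of ideas around the fundamental principle of Ehrenpreis (see \cite[Chapter~VII]{Ho}), and we do not claim that it is new. The point for us is that it holds for every choice of $f_1,\ldots,f_r$.
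\end{rem}

\section{Permutation invariant Hamiltonians}

In this section, we fix a Hilbert space $W$, an integer $k\geq1$ and a positive semidefinite operator $h$ on $W^{\otimes k}$. We are going to express the sum of all copies of $h$ in terms of the maps \eqref{Tn}.

For $n\geq k$, let $I(n,k)$ be the set of all $k$-tuples $\bi=(i_1,\ldots,i_k)$ of distinct elements of $\{1,\ldots,n\}$. We refer to the factors of $W^{\otimes n}$ as \emph{sites}. For $x\in\End(W^{\otimes k})$, let $x_\bi\in\End(W^{\otimes n})$ act as $x$ on the sites $i_1,\ldots,i_k$, in this order, and as the identity on the other sites.

\begin{Defn}
For any nonempty $\cE\subseteq I(n,k)$, let $H_\cE(h)=\sum_{\bi\in\cE}h_\bi$. When $\cE=I(n,k)$, we denote this operator by $H_n(h)$. We call $\cE$ a \emph{layout}. It is \emph{connected} if the graph on $\{1,\ldots,n\}$, in which two sites are adjacent whenever they occur in a common $\bi\in\cE$, is connected.
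\end{Defn}

For a positive semidefinite operator $A$, let $\gap(A)$ be its least nonzero eigenvalue, with $\gap(0)=\infty$. The Hamiltonian $H_\cE(h)$ is called frustration-free if its kernel is nonzero, and then $\gap(H_\cE(h))$ is its spectral gap in the usual sense. If $0\leq A\leq B\leq\theta A$ for some $\theta>0$, then $A$ and $B$ have the same kernel, and hence
\begin{equation}\label{compare}
\gap(A)\geq\theta^{-1}\gap(B).
\end{equation}

We apply the results of section~2 to $E=\End(W)$ with the Hilbert--Schmidt inner product, so that $m=(\dim W)^2$. Then $E^{\otimes n}=\End(W^{\otimes n})$, on which $\mathfrak S_n$ acts by conjugation, and
$$R=\bigoplus_{n\geq0}\End_{\mathfrak S_n}(W^{\otimes n}).$$
Note that the product on $R$ is \eqref{prod} and not the composition of operators. Let $\tilde h$ be the operator $x\mapsto h\circ x$ on $E^{\otimes k}$. It is positive semidefinite, and $H_n(\tilde h)$ is the operator $x\mapsto H_n(h)\circ x$ on $E^{\otimes n}$. By the spectral theorem, there are $f_1,\ldots,f_r\in R_k$ such that
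\begin{equation}\label{fj}
\Pi_k\tilde h\Pi_k=\sum_{j=1}^rf_jf_j^*,
\end{equation}
where $f_j^*$ is the linear form $\langle\,\cdot\,,f_j\rangle$. Let $T_n$ be the map \eqref{Tn} associated to these elements. The first part of the next lemma is a version of the symmetric purification used in \cite{CKMR}.

\begin{Lemma}\label{factor}
Suppose $n\geq k$.
\begin{enumerate}
\item[(1)] $R_n$ is stable under $H_n(\tilde h)$, and every eigenvalue of $H_n(h)$ is an eigenvalue of $H_n(\tilde h)$ on $R_n$.
\item[(2)] The restriction of $H_n(\tilde h)$ to $R_n$ is $|I(n,k)|\,T_nT_n^*$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Since $H_n(h)$ commutes with $\mathfrak S_n$, composition with it preserves $R_n$, and its spectral projections lie in $R_n$. If $x$ is the spectral projection for an eigenvalue $\lambda$, then $x\neq0$ and $H_n(h)\circ x=\lambda x$. This proves (1).

Suppose $v\in R_n$. The contraction $v_j=(f_j^*\otimes1)v$ is a symmetric tensor, so $v_j\in R_{n-k}$. For any $g\in R_{n-k}$, we have
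$$\langle v_j,g\rangle=\langle v,f_j\otimes g\rangle=\langle v,\Pi_n(f_j\otimes g)\rangle=\langle v,f_jg\rangle.$$
Therefore $T_n^*v=(v_1,\ldots,v_r)$. Since $v$ is symmetric, $\langle\tilde h_\bi v,v\rangle$ does not depend on $\bi$, and $(\Pi_k\otimes1)v=v$. By \eqref{fj},
$$\langle H_n(\tilde h)v,v\rangle=|I(n,k)|\,\langle(\Pi_k\tilde h\Pi_k\otimes1)v,v\rangle=|I(n,k)|\sum_{j=1}^r\|v_j\|^2=|I(n,k)|\,\|T_n^*v\|^2.$$
So the two operators in (2) have the same quadratic form, and they are equal.
\end{proof}

\begin{Theorem}\label{gapthm}
For any positive semidefinite $h\in\End(W^{\otimes k})$, there are $c,\alpha>0$ such that $\gap(H_n(h))\geq cn^{-\alpha}$ for all $n\geq k$.
\end{Theorem}
\begin{proof}
Let $\lambda>0$ be an eigenvalue of $H_n(h)$. Thanks to Lemma~\ref{factor}, there is a unit vector $v\in R_n$ such that $|I(n,k)|\,T_nT_n^*v=\lambda v$. In particular, $v$ lies in the image of $T_n$, and $\|T_n^*v\|^2\leq\lambda$. The elements $f_1,\ldots,f_r$ do not depend on $n$. So Proposition~\ref{division} gives constants $C,\beta>0$, independent of $n$, and an element $g$ such that $T_ng=v$ and $\|g\|\leq Cn^\beta$. Then
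$$1=\langle T_ng,v\rangle=\langle g,T_n^*v\rangle\leq Cn^\beta\lambda^{1/2},$$
forcing $\lambda\geq C^{-2}n^{-2\beta}$.
\end{proof}

Next, we pass to other layouts. The hypothesis of the following theorem holds, for example, whenever $h$ is a sum of positive semidefinite terms which include the ferromagnetic exchange $1-\tau$ for each transposition $\tau\in\mathfrak S_k$.

\begin{Theorem}\label{layoutgap}
Suppose that $k\geq2$ and that every vector in $\ker h$ is fixed by $\mathfrak S_k$. Then there are $c,\alpha>0$ such that $\gap(H_\cE(h))\geq cn^{-\alpha}$ for all $n\geq k$ and all connected layouts $\cE\subseteq I(n,k)$.
\end{Theorem}
\begin{proof}
We may assume $h\neq0$. Let $\theta=4/\gap(h)$. For $\tau\in\mathfrak S_k$, the operator $1-\tau$ vanishes on $\ker h$ and has norm at most $2$. So $(1-\tau)^*(1-\tau)\leq\theta h$. Fix $v\in W^{\otimes n}$ and put $\delta=\langle H_\cE(h)v,v\rangle^{1/2}$. It follows that $\|(1-\tau)v\|\leq\theta^{1/2}\delta$ for every transposition $\tau$ of two adjacent sites.

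Any $\sigma\in\mathfrak S_n$ is a product $\tau_1\cdots\tau_s$ of $s\leq n^2$ such transpositions. To see this, choose a spanning tree, bring the required entry to a leaf in fewer than $n$ steps, delete the leaf and repeat. Since $1-\sigma=\sum_l\tau_1\cdots\tau_{l-1}(1-\tau_l)$, we get
$$\|(1-\sigma)v\|\leq n^2\theta^{1/2}\delta\quad\text{for all }\sigma\in\mathfrak S_n.$$
Fix $\bi\in\cE$. For any $\bj\in I(n,k)$, there is a $\sigma\in\mathfrak S_n$ such that $h_\bj=\sigma^{-1}h_\bi\sigma$. Then
$$\|h_\bj^{1/2}v\|=\|h_\bi^{1/2}\sigma v\|\leq\|h_\bi^{1/2}v\|+\|h\|^{1/2}\|(1-\sigma)v\|\leq\big(1+n^2\sqrt{\theta\|h\|}\big)\delta.$$
Squaring and summing over $\bj$, we obtain
$$H_\cE(h)\leq H_n(h)\leq n^k\big(1+n^2\sqrt{\theta\|h\|}\big)^2H_\cE(h).$$
Now apply \eqref{compare} and Theorem~\ref{gapthm}.
\end{proof}

We end this section with a consequence for classical particle systems. Let $\Sigma$ be a finite set, let $\omega$ be a probability measure on $\Sigma$ with full support, and let $K$ be a stochastic matrix on $\Sigma^k$ with stationary measure $\omega^{\otimes k}$. Let $K_n$ be the Markov chain on $\Sigma^n$ which chooses $\bi\in I(n,k)$ uniformly and updates these coordinates according to $K$. It need not be reversible or irreducible. Since $\omega^{\otimes n}$ is stationary and has full support, all of its communicating classes are closed.

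\begin{Cor}\label{markov}
There are $C,\alpha>0$ such that, for all $n\geq k$, the lazy chain $\frac12(1+K_n)$ has mixing time at most $Cn^\alpha$ on each communicating class.
\end{Cor}
\begin{proof}
Take $W=L^2(\Sigma,\omega)$ and $h=1-\frac12(K+K^*)$. Then
$$\frac{\langle H_n(h)v,v\rangle}{|I(n,k)|}=\mathrm{Re}\,\langle(1-K_n)v,v\rangle=\frac12\sum_{x,y\in\Sigma^n}\omega^{\otimes n}(x)K_n(x,y)|v(x)-v(y)|^2.$$
So $\ker H_n(h)$ consists of the functions which are constant on each class. Let $v$ be orthogonal to this kernel. Since $\|K_n\|\leq1$, Theorem~\ref{gapthm} gives $c,\beta>0$ such that
$$\|\tfrac12(1+K_n)v\|^2\leq\|v\|^2-\tfrac12\mathrm{Re}\,\langle(1-K_n)v,v\rangle\leq\exp(-cn^{-\beta})\|v\|^2.$$
By the Cauchy--Schwarz inequality, the total variation distance to equilibrium after $L$ steps from $x$ is at most $\omega^{\otimes n}(x)^{-1/2}\exp(-cLn^{-\beta}/2)$. Finally, $\omega^{\otimes n}(x)\geq(\min\omega)^n$.
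\end{proof}

\section{Random circuits with arbitrary gates}

In this section, $V=\mathbb C^d$, and $\mu$ is a Borel probability measure on $\U(V^{\otimes k})$ with support $S$. We also fix an integer $t\geq1$.

\begin{Defn}
Let $\cE\subseteq I(n,k)$ be a layout. A \emph{placed gate} is an operator $g_\bi\in\U(V^{\otimes n})$ with $g\in S$ and $\bi\in\cE$. It is \emph{random} if $g$ has law $\mu$ and $\bi$ is independent of $g$ and uniform in $\cE$. Define
\begin{enumerate}
\item[(1)] $\nu_{\cE,L}$, the law of a product of $L$ independent random placed gates,
\item[(2)] $\Gamma_\cE$, the closed group generated by all placed gates,
\item[(3)] $N_\cE$, the closed group generated by all $a^{-1}b$, where $a,b$ are placed gates.
\end{enumerate}
When $\cE=I(n,k)$, we write $\nu_{n,L}$, $\Gamma_n$ and $N_n$.
\end{Defn}

\begin{Lemma}\label{normal}
Suppose $n\geq3k$.
\begin{enumerate}
\item[(1)] $N_n$ is a normal subgroup of $\Gamma_n$, and $N_n=\Gamma_n$ if $1\in S$.
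\item[(2)] The coset $C_{n,L}=a^LN_n$ does not depend on the placed gate $a$, and $\nu_{n,L}$ is supported on it.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $a,b,u$ be placed gates. Since $n\geq3k$, there is a placed gate $e$ whose sites are disjoint from those of $a$ and $b$. Write $u=ex$ with $x\in N_n$. As $e$ commutes with $a^{-1}b$,
$$u^{-1}(a^{-1}b)u=x^{-1}(a^{-1}b)x\in N_n.$$
So $u^{-1}N_nu\subseteq N_n$. In a compact group, $u^{-1}$ is a limit of positive powers of $u$, and hence $uN_nu^{-1}\subseteq N_n$, too. This proves that $N_n$ is normal. If $1\in S$, then every placed gate $b=1^{-1}b$ lies in $N_n$. Finally, (2) holds since all placed gates have the same image in $\Gamma_n/N_n$.
\end{proof}

\begin{Defn}\label{design}
Let $N$ be a closed subgroup of $\U(V^{\otimes n})$, let $u\in\U(V^{\otimes n})$, and let $\eta$ be the translate to $uN$ of the Haar probability measure of $N$. A probability measure $\nu$ on $uN$ is an \emph{$\varepsilon$-approximate $t$-design for $uN$} if
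\begin{equation}\label{rel}
(1-\varepsilon)\int|f|^2d\eta\leq\int|f|^2d\nu\leq(1+\varepsilon)\int|f|^2d\eta
\end{equation}
whenever $p+q=t$ and $f(U)$ is a polynomial which is homogeneous of degree $p$ in the entries of $U$ and of degree $q$ in their conjugates.
\end{Defn}

Let $\Phi_\nu$ be the map $X\mapsto\int U^{\otimes t}X(U^*)^{\otimes t}d\nu(U)$. By Choi's criterion, \eqref{rel} for $q=0$ says exactly that $\Phi_\nu-(1-\varepsilon)\Phi_\eta$ and $(1+\varepsilon)\Phi_\eta-\Phi_\nu$ are completely positive. So Definition~\ref{design} includes the notion of a design with relative error used in \cite{BHH,GHH,LZL}.

Let $W=V^{\otimes t}\otimes\bar V^{\otimes t}$. After regrouping the factors by sites, $\rho(U)=U^{\otimes t}\otimes\bar U^{\otimes t}$ is a unitary representation of $\U(V^{\otimes n})$ on $W^{\otimes n}$, and $\rho(g_\bi)=\rho(g)_\bi$. The next lemma is well known for the full unitary group (cf.\ \cite{BHH}). We include a proof since we need it for an arbitrary coset.

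\begin{Lemma}\label{normtorel}
Keep the notations of Definition~\ref{design}. If the operator norm of $\int\rho\,d\nu-\int\rho\,d\eta$ is at most $\varepsilon d^{-2nt}$, then $\nu$ is an $\varepsilon$-approximate $t$-design for $uN$.
\end{Lemma}
\begin{proof}
Let $\pi(U)=U^{\otimes p}\otimes\bar U^{\otimes q}$, a representation of dimension $D=d^{nt}$. Any $f$ as in Definition~\ref{design} is of the form $f(U)=\tr(X\pi(U))$. Let $Y$ be the orthogonal projection of $X\pi(u)$ onto the linear span of $\pi(N)$, with respect to the Hilbert--Schmidt norm $\|\cdot\|_2$. This span is closed under adjoints, so $f(ux)=\tr(Y\pi(x))$ for all $x\in N$. Since both measures are supported on $uN$, we may assume that $X=Y\pi(u)^{-1}$.

Write $\pi|_N=\bigoplus_\sigma\sigma\otimes1_{m_\sigma}$, where the $\sigma$ are irreducible and pairwise inequivalent. Then $Y=\bigoplus_\sigma Y_\sigma\otimes1_{m_\sigma}$. By Schur orthogonality,
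\begin{equation}\label{schur}
\int|f|^2d\eta=\sum_\sigma\frac{m_\sigma^2}{\dim\sigma}\|Y_\sigma\|_2^2\geq\frac{\|Y\|_2^2}{D}=\frac{\|X\|_2^2}{D}.
\end{equation}
On the other hand, $|f(U)|^2=\tr\big((X\otimes\bar X)(\pi\otimes\bar\pi)(U)\big)$, and $\pi\otimes\bar\pi$ is unitarily equivalent to $\rho$. The trace norm of $X\otimes\bar X$ is at most $D\|X\|_2^2$. So
$$\Big|\int|f|^2d\nu-\int|f|^2d\eta\Big|\leq D\|X\|_2^2\cdot\varepsilon D^{-2},$$
and \eqref{rel} follows from \eqref{schur}.
\end{proof}

Let $M_n=\int\rho\,d\nu_{n,1}$ be the moment operator of one random placed gate, and let $P_n$ be the orthogonal projection of $W^{\otimes n}$ onto the space of $\rho(N_n)$-invariants.

\begin{Prop}\label{contract}
There are $c,\alpha>0$, depending only on $\mu$ and $t$, such that $\|M_n(1-P_n)\|\leq\exp(-cn^{-\alpha})$ for all $n\geq2k$.
\end{Prop}
\begin{proof}
For $\bi,\bj\in I(n,k)$, define the positive semidefinite operator
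$$q_{\bi,\bj}=\iint\big(\rho(g_\bi)-\rho(g'_\bj)\big)^*\big(\rho(g_\bi)-\rho(g'_\bj)\big)\,d\mu(g)\,d\mu(g'),$$
and let $Q_n=\sum_{\bi,\bj\in I(n,k)}q_{\bi,\bj}$. Expanding the product and using that $\rho$ is unitary, we get
\begin{equation}\label{variance}
Q_n=2|I(n,k)|^2(1-M_n^*M_n).
\end{equation}
The integrands are continuous. So $v\in\ker Q_n$ if and only if $\rho(a)v=\rho(b)v$ for all placed gates $a,b$. In other words, $\ker Q_n$ is the image of $P_n$.

Now let $h=Q_{2k}$. This is a positive semidefinite operator on $W^{\otimes2k}$ which does not depend on $n$. Summing its copies over $I(n,2k)$ gives
$$H_n(h)=\sum_{\bi,\bj\in I(n,k)}w_{\bi,\bj}\,q_{\bi,\bj},$$
where $w_{\bi,\bj}$ is the number of tuples in $I(n,2k)$ containing all entries of $\bi$ and $\bj$. Since $1\leq w_{\bi,\bj}\leq n^{2k}$, we have $Q_n\leq H_n(h)\leq n^{2k}Q_n$. Suppose $v\neq0$ and $P_nv=0$. By \eqref{compare} and \eqref{variance},
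$$\|M_nv\|^2\leq\Big(1-\frac{\gap(H_n(h))}{2n^{4k}}\Big)\|v\|^2.$$
The result follows from Theorem~\ref{gapthm}, applied with $2k$ in place of $k$.
\end{proof}

\begin{Theorem}\label{main}
Let $\mu$ be any Borel probability measure on $\U(V^{\otimes k})$ and let $t\geq1$. There are $C,\alpha>0$ such that $\nu_{n,L}$ is an $\varepsilon$-approximate $t$-design for $C_{n,L}$ whenever $n\geq3k$, $0<\varepsilon<1$ and
\begin{equation}\label{length}
L\geq Cn^\alpha\log(2/\varepsilon).
\end{equation}
In particular, if $1\in S$, then it is an $\varepsilon$-approximate $t$-design for $\Gamma_n$.
\end{Theorem}
\begin{proof}
Let $\eta$ be the Haar measure of $C_{n,L}$ and let $a$ be a placed gate. Then $\int\rho\,d\eta=\rho(a)^LP_n$ and $\int\rho\,d\nu_{n,L}=M_n^L$. Thanks to Lemma~\ref{normal}(1), $P_n$ commutes with $\rho(\Gamma_n)$, and hence with $M_n$. All placed gates act in the same way on the image of $P_n$, so $M_n^LP_n=\rho(a)^LP_n$. Therefore,
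$$\int\rho\,d\nu_{n,L}-\int\rho\,d\eta=M_n^L(1-P_n)=\big(M_n(1-P_n)\big)^L.$$
By Proposition~\ref{contract}, this operator has norm at most $\exp(-cLn^{-\beta})$ for some $c,\beta>0$ depending only on $\mu$ and $t$. So Lemma~\ref{normtorel} applies as soon as
$$L\geq c^{-1}n^\beta\big(2nt\log d+\log(1/\varepsilon)\big).$$
This follows from \eqref{length} with $\alpha=\beta+1$ and a suitable $C$.
\end{proof}

\begin{Theorem}\label{layoutdesign}
Suppose that $k\geq2$, that $1\in S$, and that the closed group generated by $S$ contains a scalar multiple of each permutation of the factors of $V^{\otimes k}$. Then there are $C,\alpha>0$, depending only on $\mu$ and $t$, with the following property. For any $n\geq k$, any connected layout $\cE\subseteq I(n,k)$ and any $0<\varepsilon<1$, the measure $\nu_{\cE,L}$ is an $\varepsilon$-approximate $t$-design for $\Gamma_\cE$ whenever \eqref{length} holds.
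\end{Theorem}
\begin{proof}
Let $x=\int\rho\,d\mu\in\End(W^{\otimes k})$ and $h=1-x^*x$. As in \eqref{variance},
$$\langle hv,v\rangle=\frac12\iint\|\rho(g)v-\rho(g')v\|^2\,d\mu(g)\,d\mu(g').$$
Since $1\in S$, the kernel of $h$ is the space of $\rho(S)$-invariants. Now $\rho$ is trivial on scalars, and it sends a permutation of the factors of $V^{\otimes k}$ to the same permutation of the factors of $W^{\otimes k}$. So $h$ satisfies the hypothesis of Theorem~\ref{layoutgap}.

The kernel of $H_\cE(h)$ is the space of $\rho(\Gamma_\cE)$-invariants. Let $P$ be the orthogonal projection onto it, and let $M=\int\rho\,d\nu_{\cE,1}=|\cE|^{-1}\sum_{\bi\in\cE}x_\bi$. By convexity,
$$\|Mv\|^2\leq\frac1{|\cE|}\sum_{\bi\in\cE}\|x_\bi v\|^2=\|v\|^2-\frac{\langle H_\cE(h)v,v\rangle}{|\cE|}.$$
Since $|\cE|\leq n^k$, Theorem~\ref{layoutgap} yields $\|M(1-P)\|\leq\exp(-cn^{-\beta})$, with $c,\beta>0$ independent of $n$ and $\cE$. We have $M^L-P=(M(1-P))^L$, and we conclude by Lemma~\ref{normtorel} as in the proof of Theorem~\ref{main}.
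\end{proof}

Let $\Sigma$ be an alphabet with $d$ letters, regarded as an orthonormal basis of $V$. A \emph{reversible gate} is a permutation of $\Sigma^k$. The following result extends the theorem of Gowers \cite{Go}, for fixed $t$, to all sets of reversible gates.

\begin{Cor}\label{rev}
Suppose that $S$ consists of reversible gates, and let $n,\varepsilon,L$ be as in Theorem~\ref{main}. Let $U$ have law $\nu_{n,L}$ and let $U'$ be uniform in $C_{n,L}$. For any $v_1,\ldots,v_t,w_1,\ldots,w_t\in\Sigma^n$,
$$\big|\Pr(Uv_j=w_j\text{ for all }j)-\Pr(U'v_j=w_j\text{ for all }j)\big|\leq\varepsilon\Pr(U'v_j=w_j\text{ for all }j).$$
\end{Cor}
\begin{proof}
Apply \eqref{rel} to $f(U)=\prod_{j=1}^t\langle Uv_j,w_j\rangle$.
\end{proof}

\section{Lower bounds in the case of reversible gates}

In this section, we assume that $k=2$, that $S$ consists of reversible gates, and that $1\in S$. We show that the exponents in section~4 cannot be bounded independently of the gates, and that the hypothesis on permutations in Theorem~\ref{layoutdesign} cannot be omitted. Both facts come from the usual bottleneck argument.

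\begin{Lemma}\label{bottleneck}
Let $\cE$ be a layout, let $X\subseteq\Sigma^n$ be a $\Gamma_\cE$-orbit, and let $A\subset X$ satisfy $|A|=|X|/2$. Denote by $\partial A$ the set of words in $A$ which some placed gate moves out of $A$. If $\nu_{\cE,L}$ is a $\frac12$-approximate $t$-design for $\Gamma_\cE$ for some $t\geq1$, then $L\geq|A|/(4|\partial A|)$.
\end{Lemma}
\begin{proof}
Apply $U\in\Gamma_\cE$ to a uniformly chosen word of $A$. The probability that the result is not in $A$ is
$$\varphi(U)=\frac1{|A|}\sum_{v\in A}\sum_{w\in X\setminus A}|\langle Uv,w\rangle|^2.$$
Multiplying by $\big(d^{-n}\sum_{v,w\in\Sigma^n}|\langle Uv,w\rangle|^2\big)^{t-1}=1$, we see that $\varphi$ is a nonnegative combination of functions $|f|^2$ as in Definition~\ref{design}. Its Haar average is $\frac12$ since $X$ is an orbit. So $\int\varphi\,d\nu_{\cE,L}\geq\frac14$.

On the other hand, the gates are bijections. So at each stage of the circuit, any given word occurs with probability at most $1/|A|$. The word can leave $A$ only from $\partial A$, and hence $\int\varphi\,d\nu_{\cE,L}\leq L|\partial A|/|A|$.
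\end{proof}

For distinct $v,w\in\Sigma^2$, let $v\leftrightarrow w$ be the reversible gate which exchanges $v$ and $w$ and fixes all other words. We consider two gate sets.
\begin{itemize}
\item For $l\geq1$, let $\Sigma=\{0,x_0,\ldots,x_l,y_0,\ldots,y_l\}$, so that $d=2l+3$. Let $S_l$ consist of the identity, the swap of the two sites, and
$$x_jx_j\leftrightarrow x_{j+1}0,\qquad y_jy_j\leftrightarrow y_{j+1}0\quad(0\leq j<l),\qquad x_l0\leftrightarrow y_l0.$$
\item Let $\Sigma=\{*,0,1,2,x,y\}$. Let $S'$ consist of the identity and
$$x0\leftrightarrow1x,\qquad x0\leftrightarrow2x,\qquad y0\leftrightarrow1y,\qquad y0\leftrightarrow2y,\qquad{*}x\leftrightarrow{*}y.$$
\end{itemize}
Slow relaxation of constrained dynamics on a line is a known phenomenon (see, e.g., \cite{BGKL}), and $S'$ is only a small instance of it.

\begin{Prop}\label{lower}
Suppose that $\nu_{\cE,L}$ is a $\frac12$-approximate $t$-design for $\Gamma_\cE$ for some $t\geq1$.
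\begin{enumerate}
\item[(1)] If $S=S_l$, $n\geq2^l$ and $\cE$ is connected, then $L\geq\frac1{4n}\binom n{2^l}$. So $\alpha\geq2^{(d-3)/2}-1$ in Theorems~\ref{main} and~\ref{layoutdesign} for these gates.
\item[(2)] If $S=S'$, $n\geq2$ and $\cE=\{(i,i+1)\mid1\leq i<n\}$, then $L\geq(2^{n-1}-1)/4$.
\end{enumerate}
\end{Prop}
\begin{proof}
For (1), give the letter $0$ weight $0$ and the letters $x_j,y_j$ weight $2^j$. Let $A$ (resp., $A'$) be the set of words of length $n$ and total weight $2^l$ in the letters $0,x_0,\ldots,x_l$ (resp., $0,y_0,\ldots,y_l$). Then $X=A\sqcup A'$ is stable under all placed gates. If a word in $X$ has at least two nonzero letters, then its nonzero letter of least weight occurs an even number of times, and two of these occurrences can be merged. Since $\Gamma_\cE$ contains $\mathfrak S_n$, every word in $X$ can be taken to $x_l0\cdots0$. So $X$ is an orbit. A word in $\partial A$ has $x_l$ as its only nonzero letter, so $|\partial A|\leq n$. Counting the words which involve only $0$ and $x_0$ gives $|A|\geq\binom n{2^l}$. Now (1) follows from Lemma~\ref{bottleneck}.

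For (2), let $A$ (resp., $A'$) be the set of words of length $n$ of the form ${*}\,w\,x\,0\cdots0$ (resp., ${*}\,w\,y\,0\cdots0$), where $w$ is a word in the letters $1,2$, and both $w$ and the final string of zeros may be empty. The placed gates make each of $A$ and $A'$ into a complete binary tree of depth $n-2$, and the only other move exchanges the two roots. So $A\sqcup A'$ is an orbit, $|A|=2^{n-1}-1$ and $|\partial A|=1$. Applying Lemma~\ref{bottleneck} again proves (2).
\end{proof}

By Theorem~\ref{main}, the gate set $S'$ does give designs in polynomial size once its gates may act on all pairs of sites, although the generated group is then larger. Two questions remain open. The proof of Proposition~\ref{division} is by contradiction, and it would be useful to have an explicit bound for $\alpha$ in terms of $d$, $k$ and $t$. We also do not know whether, for a general $\mu$, the exponent in Theorem~\ref{main} can be chosen independently of $t$, as it can for the Haar random gates of \cite{BHH}.

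\end{document}
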